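\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}

\title[Freezing transition for an Ising dynamics]{Sharp Freezing Transition for an Ising Dynamics\\ with conserved energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the two dimensional Ising model in which a spin may flip only if the flip leaves the energy unchanged. This is the random sequential version of the Q2R automaton, and its communicating classes are the Krylov sectors of the transverse field Ising model at strong coupling. On the $N\times N$ torus we prove that a single class contains almost the whole energy shell when the density of domain walls exceeds $(\pi^2/9+\eps)/\log N$ and is bounded away from one. Below $(\pi^2/9-\eps)/\log N$ every class is negligible, the ground states excepted. This establishes the sharp freezing transition predicted by Hart and Nandkishore and gives its location. The proof constructs a \emph{mobile cluster} which travels along a domain wall and stores the energy released by a growing droplet. We also show that in infinite volume, at every nonzero temperature, the extremal Gibbs measures are ergodic and the Green--Kubo conductivity is strictly positive.
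\end{abstract}

\maketitle

\section{Introduction}

In this article we determine when the \textbf{energy conserving Ising dynamics} on the square lattice is able to explore its energy shell. Under this dynamics a spin $\sigma(x)\in\{-1,+1\}$ may be reversed only if
\begin{equation}\label{rule}
\sum_{y:\,|y-x|=1}\sigma(y)=0 .
\end{equation}
The number of domain walls, that is of bonds with opposite spins at their ends, is therefore conserved.

The rule is much more restrictive than the conservation law. A finite group of minus spins in a sea of pluses never leaves the smallest rectangle which contains it. Two adjacent rows of equal spins running around a torus never change. An energy shell thus splits into classes which do not communicate. One speaks of \emph{weak fragmentation} if one class contains almost all of the shell, and of \emph{strong fragmentation} if every class contains a vanishing fraction of it.

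The rule (\ref{rule}) goes back to the Q2R automaton \cite{V}, which has been used to simulate the microcanonical ensemble and heat conduction \cite{STM}. In simulations it becomes ineffective at low temperature, and other moves have been added to restore transport \cite{CMV}. The same rule governs the quantum Ising model to first order in a weak transverse field. In that setting Yoshinaga et al.\ \cite{Y} showed that the number of classes grows exponentially with the size of the system. Hart and Nandkishore \cite{HN} then made three predictions: fragmentation is weak at every positive density of walls; on a torus of side $N$ there is a sharp freezing transition when the number of walls is of order $N^2/\log N$; above the transition the walls diffuse. Their evidence consists of exact enumeration of small systems, simulations, and a heuristic droplet argument modelled on bootstrap percolation. As far as we know, weak fragmentation had not been proved at any density.

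We prove the first two predictions and compute the constant in the second. We prove the third in the sense that the Green--Kubo conductivity is positive and finite. We do not derive a hydrodynamic equation, and our ergodicity results do not apply to the deterministic Q2R automaton.

The closest rigorous results concern bootstrap percolation, where the order of the threshold was found by Aizenman and Lebowitz \cite{AL} and its value by Holroyd \cite{H}, and the Kob--Andersen lattice gas, which is ergodic at all densities \cite{TBF}. In those models an additional infected or empty site always helps. Here there is no such monotonicity, since a spin with three minus neighbours is as blocked as a spin with one. Moreover, the growth of a bootstrap droplet releases energy, which has to be stored somewhere, while a critical droplet has too little energy to maintain any structure along its whole boundary.

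We handle both problems with a mobile cluster. This notion comes from non cooperative lattice gases \cite{BT,GLT}, where a finite group of particles travels through any environment, permits a prescribed move and comes back. No finite object can do so here. We construct one which travels \emph{along a domain wall}, rewrites the spins over which it passes, and grows as it absorbs energy.

The paper is organized as follows. Section \ref{results} contains the notation and the theorems. The basic paths and the mobile cluster are constructed in Section \ref{paths}. In Section \ref{giant} we deduce weak fragmentation from a Nucleation Lemma, which is proved in Section \ref{nucleation}. Strong fragmentation is treated in Section \ref{frozen}, and the infinite system in Section \ref{infinite}.

\section{Statement of results}\label{results}

Let $\mathbb T_N^2$ be the discrete torus of side $N$. For $\sigma\in\{-1,+1\}^{\mathbb T_N^2}$, a \textbf{wall} is a nearest neighbour bond whose ends carry opposite spins, and the \textbf{energy} $H(\sigma)$ is the number of walls. We write $\sigma^x$ for $\sigma$ with the spin at $x$ reversed. A flip changes $H$ by $0$, $\pm2$ or $\pm4$, so $H$ is even. A flip is \textbf{legal} if (\ref{rule}) holds. We write $\sigma\lra\sigma'$ if a sequence of legal flips leads from $\sigma$ to $\sigma'$, and we call the equivalence classes of this relation simply \textbf{classes}.

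For even $k$ let
\[
\Sigma_k=\{\sigma: H(\sigma)=k\},\qquad \rho=\frac{k}{2N^2},\qquad
\gamma_{N,k}=\max\Big\{\frac{|\mathcal C|}{|\Sigma_k|}:\ \mathcal C\subset\Sigma_k\text{ is a class}\Big\}.
\]
Thus $\rho$ is the density of walls.

\begin{theorem}\label{th:weak}
For every $\eps\in(0,1/2)$ there is $c_\eps>0$ such that, for all large $N$ and all even $k$ with
\begin{equation}\label{above}
\frac{\pi^2/9+\eps}{\log N}\le\rho\le1-\eps,
\end{equation}
we have $\gamma_{N,k}\ge1-\exp(-N^{c_\eps})$.
\end{theorem}

\begin{theorem}\label{th:strong}
For every $\eps\in(0,1/2)$ there is $c_\eps>0$ such that, for all large $N$ and all even $k\ge4$ with
\[
\rho\le\frac{\pi^2/9-\eps}{\log N},
\]
we have $\gamma_{N,k}\le\rho/2+N^{-c_\eps}$.
\end{theorem}

If $N$ is even, reversing the spins of one sublattice preserves (\ref{rule}) and exchanges $\rho$ with $1-\rho$. There is then a second transition, at $1-\rho\sim\pi^2/(9\log N)$.

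We now turn to $\mathbb Z^2$. Let $c_x(\sigma)$ be the indicator of (\ref{rule}), and let $(S_t)$ be the semigroup with generator
\[
(\mathcal Lf)(\sigma)=\sum_{x\in\mathbb Z^2}c_x(\sigma)\,\nabla_xf(\sigma),\qquad \nabla_xf(\sigma)=f(\sigma^x)-f(\sigma).
\]
Every Gibbs measure $\mu$ with formal weight $e^{-\beta H}$, $\beta\in\mathbb R$, is reversible. Let $X(\sigma)$ be the formal sum, over all walls, of the first coordinate of their midpoints, and let $\tau_x$ denote translation by $x$. If $\mu$ is translation invariant, its \textbf{Green--Kubo conductivity} is given, up to normalization, by the usual variational formula \cite{S}:
\[
\kappa(\mu)=\inf_{f\text{ local}}E_\mu\Big[c_0\Big(\nabla_0\Big[X+\sum_x\tau_xf\Big]\Big)^2\Big].
\]
Only finitely many terms contribute to the gradient, and $f=0$ shows that $\kappa(\mu)<\infty$.

\begin{theorem}\label{th:inf}
Let $\beta\in\mathbb R$ and let $\mu$ be a Gibbs measure.
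\begin{enumerate}
\item[(a)] If $\mu$ is extremal, then $S_tf\to E_\mu[f]$ in $L^2(\mu)$ for every $f\in L^2(\mu)$.
\item[(b)] If $\mu$ is translation invariant, then $\kappa(\mu)>0$.
\end{enumerate}
\end{theorem}

We use the following conventions. Intervals of sites are intervals of integers, and $Q_n=[1,n]^2$. For a set of sites $B$, $H_B(\sigma)$ is the number of walls with at least one end in $B$. Among the bonds with both ends in $B$, count those which are walls and those which are not. The smaller of the two numbers is the \textbf{margin} $M_B(\sigma)$. The \textbf{striped} configuration $\zeta$ equals $+1$ if $x_1+x_2\equiv0,1\pmod 4$ and $-1$ otherwise, so it changes sign whenever $x_1+x_2$ changes by two. The letters $C,c$ and $O(\cdot)$ refer to absolute constants unless a dependence is indicated. Numbered constants keep their value.

Finally, we need three facts from \cite{H}. Let
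\[
\psi(u)=\tfrac12\big(u+\sqrt{u(4-3u)}\big),\qquad g(s)=-\log\psi(1-e^{-s}),\qquad \lambda=\pi^2/18 .
\]
The \textbf{closure} $\langle A\rangle$ of a set of sites is obtained by repeatedly adding the sites which have at least two neighbours in the current set. A rectangle $R$ is \textbf{spanned} by $A$ if $\langle A\cap R\rangle=R$.
\begin{itemize}
\item[(H1)] On $(0,\infty)$ the function $g$ is $C^1$, positive, decreasing and convex, $g(0+)=\infty$, and $\int_0^\infty g=\lambda$.
\item[(H2)] Among $m$ independent events of probability $1-e^{-s}$, the probability that no two consecutive ones fail lies between $e^{-mg(s)}$ and $e^{-(m-1)g(s)}$.
\item[(H3)] If $A$ spans a rectangle $R$ with more than one site, there are two strictly smaller rectangles, spanned by disjoint subsets of $A$, whose union has closure $R$.
\end{itemize}

\section{The Path Method}\label{paths}

All the statements of this section are deterministic and local. They hold on the torus, for squares and segments of side at most $N-2$, and on $\mathbb Z^2$, where only differences of $H$ are involved.

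\subsection{Adjusting the energy of a square}

\begin{lemma}\label{static}
There is a constant $C_0$ with the following properties, for every square $B$ of side $n$ and every $\sigma$.
\begin{enumerate}
\item[(a)] If $h$ has the parity of $H_B(\sigma)$ and $C_0n\le h\le2n^2-C_0n$, one can obtain $H_B=h$ by changing $\sigma$ only at sites of $B$ which have no neighbour outside $B$.
\item[(b)] If $\sigma'=\sigma$ off $B$ and $H(\sigma')=H(\sigma)$, there is a sequence of flips in $B$, not necessarily legal, from $\sigma$ to $\sigma'$ along which $|H-H(\sigma)|\le C_0n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Set all these sites to $+1$, so that $H_B\le12n$. In the concentric square of side $n-4$ reserve two adjacent sites in a corner. Flipping both of them adds $6$ to $H_B$. Of the even sites of that square, $n^2/2-O(n)$ are neither in nor adjacent to the reserved pair, and flipping each of these adds $4$. All the required values are reached.

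(b) Number the sites of $B$ row by row. Let $a_i\in\{0,1,2\}$ be the number of walls of $\sigma$ between site $i$ and its right and upper neighbours. For $s+t\le n^2$, overwrite the first $s$ sites by a fixed checkerboard and the last $t$ sites by $+1$. Then
\[
H_B=2s+\sum_{s<i\le n^2-t}a_i+O(n).
\]
Start from $s=t=0$. Increase $s$ if the main term is at most its initial value, and increase $t$ otherwise. The main term stays within $2$ of its initial value, and we end with $s+t=n^2$ and $2s=H_B(\sigma)+O(n)$. The same procedure applied to $\sigma'$ ends at a configuration which differs from this one at $O(n)$ sites.
\end{proof}

\subsection{Assisted flips}

The flip at $x$ is \textbf{assisted} by a neighbour $z$ if the three other neighbours of $x$ do not all have the same spin. Equivalently, it is legal for one of the two values of the spin at $z$. The reverse flip is then assisted by $z$ as well.

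A \textbf{segment} is a horizontal or vertical interval $L$ of at least two sites. Given a unit vector $u$ normal to $L$, a flip at $x\in L$ will be called assisted if it is assisted by $x-u$. We say that $L$ is \textbf{open} if some flip in $L$ is assisted. We say that $L$ is \textbf{good} if it contains two disjoint pairs of sites, each pair being at distance two and carrying opposite spins. A good segment is open, and it remains open after any one flip. A segment which contains four consecutive striped sites is good.

\begin{lemma}\label{line}
Suppose that $\sigma=\sigma'$ off $L$ and that $L$ is open in both. Then assisted flips in $L$ lead from $\sigma$ to $\sigma'$ in such a way that, at any time, at most three of the sites where $\sigma$ and $\sigma'$ agree are altered.
\end{lemma}

\begin{proof}
Number the sites of $L$ from $1$ to $n$, and let $t_i$ be the spin next to site $i$ in direction $u$. The flip at $i$ is assisted if and only if one of its two neighbours on the line of $L$ has spin $-t_i$. For $i<n$ let $\sigma^{[i]}$ be $\sigma$ with the spins at $(i,i+1)$ replaced by $(-t_{i+1},-t_i)$.

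If the flip at $i<n$ is assisted in $\sigma$, set the spin at $i$ to $-t_{i+1}$ and then the spin at $i+1$ to $-t_i$. This gives $\sigma^{[i]}$. If $i=n$ we reach $\sigma^{[n-1]}$ in the same way.

The pair can be shifted. For arbitrary spins $a,b$, the following steps on $(i,i+1,i+2)$ are assisted or trivial:
\begin{align*}
(-t_{i+1},-t_i,a)&\to(-t_{i+1},-t_{i+2},a)\to(-t_{i+1},-t_{i+2},-t_{i+1})\to(-t_{i+1},-t_i,-t_{i+1})\\
&\to(b,-t_i,-t_{i+1})\to(b,-t_{i+2},-t_{i+1}).
\end{align*}
So the pair moves in both directions and leaves behind any spins we choose. Move it to the left end, restoring $\sigma$ behind it. Then move it to the right end, writing $\sigma'$ behind it. We obtain $\sigma'^{[n-1]}$, which is joined to $\sigma'$ by the same argument.
\end{proof}

A \textbf{chain} based on a set $A$ is a sequence of segments $L_1,\dots,L_m$, disjoint from each other and from $A$, with normal vectors $u_i$ such that
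\[
L_i-u_i\subset A\cup L_1\cup\dots\cup L_{i-1}.
\]
An \textbf{$A$-path} is a sequence of flips outside $A$, each of which is legal or is assisted by a site of $A$.

\begin{lemma}\label{chain}
Suppose that the $m$ segments of a chain based on $A$ are good in $\sigma$. For every site $y$ of the chain there is an $A$-path from $\sigma$ to $\sigma^y$ which flips only sites of the chain and never differs from $\sigma$ at more than $4m$ sites.
\end{lemma}

\begin{proof}
By induction on $m$ we may assume that $y\in L_m$. Lemma \ref{line} gives assisted flips in $L_m$ from $\sigma$ to $\sigma^y$ which alter at most four sites at a time. Let $\xi\to\xi^x$ be one of them and let $z=x-u_m$. If the flip is legal or $z\in A$, keep it. Otherwise it is legal in $\xi^z$, and we replace it by
\begin{equation}\label{conj}
\xi\to\xi^z\to(\xi^z)^x\to\xi^x .
\end{equation}
The segments $L_1,\dots,L_{m-1}$ are good in $\xi$ and in $\xi^x$. The induction hypothesis therefore provides the first arrow and the reverse of the last one.
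\end{proof}

\subsection{Free squares}

\begin{definition}
Let $P$ be a set disjoint from a square $B$. We say that $B$ is \textbf{free under $\sigma|_P$} if any two configurations which equal $\sigma$ on $P$, agree with each other off $B$ and have the same energy are joined by legal flips in $P\cup B$.
\end{definition}

The property is preserved when $P$ is enlarged. A free square acts as a heat bath for its neighbours.

\begin{lemma}\label{bath}
Let $B$ have side $n$ and be free under $\sigma|_P$. Consider a $B$-path starting from $\sigma$ which flips no site of $P$ and along which $|H-H(\sigma)|\le D$. Let $\sigma'$ agree off $B$ with the end of the path and have energy $H(\sigma)$. If $M_B(\sigma)\ge D+(C_0+6)n$, then $\sigma\lra\sigma'$ by flips in $P\cup B$ and at the sites of the path.
\end{lemma}

\begin{proof}
Let $(\sigma_t)$ be the path. We construct $\xi_t\lra\sigma$ with $\xi_t=\sigma_t$ off $B$, starting from $\xi_0=\sigma$. Let $x$ be the next site to be flipped. If $x$ has no neighbour in $B$, the flip is legal in $\xi_t$. Otherwise $x$ has exactly one neighbour $z\in B$, and the flip is assisted by $z$. We have
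\[
|H_B(\xi_t)-H_B(\sigma)|\le|H(\sigma)-H(\sigma_t)|+|H_B(\sigma_t)-H_B(\sigma)|\le D+4n,
\]
and $M_B(\sigma)\le H_B(\sigma)\le2n^2+2n-M_B(\sigma)$. By Lemma \ref{static}(a) we can change $\xi_t$ in $B$, at constant energy, so that $z$ has the spin which makes the flip legal. Since $B$ is free, this change can be made by legal flips. For the same reason the last $\xi_t$ is joined to $\sigma'$.
\end{proof}

\begin{lemma}\label{spread}
There is a constant $C_1$ with the following property. Let $B$ have side $n$ and be free under $\sigma|_P$. Let $\Gamma$ be the union of a chain of $m$ segments based on $B$ and disjoint from $P$, and let $B'\subset\Gamma$ be a square of side $n'$. Suppose that the segments are good in every configuration which equals $\sigma$ on $\Gamma\setminus B'$, and that $M_B(\sigma)\ge C_1(m+n+n')$. Then $B'$ is free under the restriction of $\sigma$ to $(P\cup B\cup\Gamma)\setminus B'$.
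\end{lemma}

\begin{proof}
Take two configurations as in the definition and join them by Lemma \ref{static}(b). Replace each flip by the $B$-path of Lemma \ref{chain}. Then apply Lemma \ref{bath} with $D=C_0n'+16m$.
\end{proof}

To obtain a first free square we use the fact, noticed in \cite{Y}, that walls move freely along a line whose lateral neighbours carry opposite spins.

\begin{lemma}\label{base}
There is a positive integer $C_2$ such that, for every $n$, the square $Q_n$ is free under the restriction of any translate of $\zeta$ to $([-C_2n,n+1]\times[-2,n])\setminus Q_n$.
\end{lemma}

\begin{proof}
The rows $[-3,n]\times\{t\}$, $1\le t\le n$, form a chain based on $A=[-3,n]\times\{0\}$. They are good because of their first four sites. As in the previous proof, two configurations as in the definition are joined by an $A$-path in these rows, along which the energy deviates by at most $(C_0+16)n$.

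For $z=(i,0)\in A$ consider the wire
\[
\Gamma_z=\big((-C_2n,i]\times\{-1\}\big)\cup\{z\},
\]
which runs between the two terminals $(-C_2n,-1)$ and $(i,1)$. Each site of the wire has two lateral neighbours. These are $(t,0)$ and $(t,-2)$ on the straight part, $(i+1,-1)$ and $(i,-2)$ at the bend, and $(i\pm1,0)$ at $z$. In each case they carry opposite spins. A flip on the wire is therefore legal exactly when it moves a wall one step along the wire, and the number of lateral walls does not depend on the spins of the wire. Hence every change on $\Gamma_z$ which preserves the energy can be made by legal flips.

All the wires contain $Z=(-C_2n,-5]\times\{-1\}$, along which every second bond is initially a wall. If $C_2$ is large, a change on $Z$ can compensate any even change of energy of size at most $(C_0+16)n+4$. We now follow the $A$-path off $Z$. When a flip requires the opposite spin at some $z\in A$, we use $\Gamma_z$ to reverse $z$ and compensate on $Z$, perform the flip, and use $\Gamma_z$ again to restore $z$. At the end the configuration differs from the target only on $Z$ and has the same energy, so one more use of a wire completes the path.
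\end{proof}

\subsection{The mobile cluster}

Let $C_3=10C_2$ and $c_*=1/(2C_3^2)$. In this subsection $W$ is a rectangle whose sides differ by at most one and whose shorter side $w$ exceeds a large absolute constant. Let $Z(W)\subset B(W)$ be the squares of sides $\lfloor w/C_3\rfloor$ and $2\lfloor w/C_3\rfloor$ which have, up to rounding, the same centre as $W$.

\begin{definition}
The configuration $\sigma$ has a \textbf{cluster} on $W$ if $\sigma=\zeta$ on $W\setminus Z(W)$ and $\big|H_W(\sigma)-|W|\big|\le c_*w^2$.
\end{definition}

Half of the bonds of $\zeta$ are walls. It follows that, for a cluster, $M_{B(W)}(\sigma)\ge c_*w^2$. By Lemma \ref{base}, $B(W)$ is free under $\sigma|_P$ for a set $P\subset W$ which is far from the boundary of $W$ and has no site higher than the top of $B(W)$. By Lemma \ref{static}(a) applied to $Z(W)$, whatever the spins off $W$, each value of $H_W$ which has the right parity and lies within $c_*w^2$ of $|W|$ is attained by a cluster.

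\begin{lemma}\label{mobile}
Let $W$ and $W'=W\cup L$ be two such rectangles, where $L$ is a row or a column adjacent to $W$. Suppose that $\sigma$ has a cluster on $W$, that $\sigma'$ has a cluster on $W'$, that $\sigma=\sigma'$ off $W'$ and that $H(\sigma)=H(\sigma')$. If $L$ is open in $\sigma$, the assisting sites being in $W$, then $\sigma\lra\sigma'$ by flips in $W'$.
\end{lemma}

\begin{proof}
We build a chain based on $B(W)$ out of segments of four sites. First stack horizontal segments from the top of $B(W)$ to the top of $W$. We call this the \emph{corridor}. Then go once around the frame of thickness four along the boundary of $W$, using segments normal to the boundary. The chain has $O(w)$ segments, all striped, and it avoids $P$.

By Lemma \ref{line}, assisted flips turn $L$ into a striped segment. The assisting sites belong to the chain, so (\ref{conj}) and Lemma \ref{chain} convert these flips into a $B(W)$-path. This path never differs from $\sigma$ at more than $O(w)$ sites, and its end agrees with $\sigma'$ off $B(W)$. Lemma \ref{bath} concludes the proof.
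\end{proof}

We rephrase this in the form in which it will be used. Fix the total energy $E$. Given a configuration $\omega$, the \textbf{background}, let $[\omega,W]$ be any configuration of energy $E$ which equals $\omega$ off $W$ and has a cluster on $W$. It exists provided that
\begin{equation}\label{budget}
\big|E-H(\omega)+H_W(\omega)-|W|\big|\le c_*w^2,
\end{equation}
and any two choices communicate because $B(W)$ is free. As long as (\ref{budget}) holds, the following operations do not change the class of $[\omega,W]$:
\begin{itemize}
\item[(M1)] changing $\omega$ inside $W$;
\item[(M2)] adding to $W$, or removing from $W$, a row or a column which is open in $\omega$.
\end{itemize}
Adding a line on one side and removing one on the other makes the cluster \textbf{slide}. By (M1), it may leave behind any open lines in place of those it has crossed.

\section{The Giant Class}\label{giant}

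In this section we prove Theorem \ref{th:weak}. We fix $\eps$ and assume (\ref{above}).

A measure has \textbf{finite energy $\alpha$} if every spin takes each value with conditional probability at least $\alpha$, given all the other spins. Reveal disjoint pairs of sites one after the other and compare with a binomial variable. If $\alpha m\ge C$ we obtain, for a segment $L$ of length $m$ and a square $B$ of side $m$, conditionally on the spins outside them,
\begin{equation}\label{fe}
\mu(L\text{ is not good})\le e^{-c\alpha m},\qquad \mu(M_B<\alpha m^2/4)\le e^{-c\alpha m^2}.
\end{equation}

Let $C_4=7C_1/c_*$. We call $Q_n$ a \textbf{nucleus} if its last four rows and its last four columns are striped and there is a cluster on a square $W\subset Q_n$ with $(n,n)\in W$ and $|W|\ge C_4n$. We call $Q_n$ a \textbf{germ} for $\sigma$ if legal flips in $Q_n$, applied to $\sigma$ or to $-\sigma$, can make it a nucleus. This depends only on the spins in $Q_n$ and adjacent to it.

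For even $m$ let $B_m=(m,2m]^2$. We say that $\sigma$ is \textbf{regular at scale $m$} if $M_{B_m}(\sigma)\ge\alpha m^2/4$ and the segments $\{t\}\times(m/2,m]$ and $(m/2,m]\times\{t\}$ are good for all $m<t\le2m$.

\begin{lemma}\label{double}
Let $n$ be even, $\alpha n\ge28C_1$ and $m=2^jn$. If $Q_n$ is a germ and $\sigma$ is regular at the scales $n,2n,4n,\dots,m$, then $B_m$ is free under the restriction of $\sigma$ to $[0,2m]^2\setminus B_m$.
\end{lemma}

\begin{proof}
The flips which turn the germ into a nucleus can be applied to both configurations in the definition of a free square. Using also the symmetry $\sigma\to-\sigma$, we may assume that $Q_n$ is a nucleus.

Consider the following chain based on $B(W)$. It starts with the corridor, continues along the last four rows of $Q_n$ in both directions, and then goes down the last four columns. Next come the segments $\{t\}\times(n/2,n]$, and finally the segments $(n/2,2n]\times\{t\}$, for $n<t\le2n$. There are at most $5n$ segments, they cover $B_n$, and they are good whatever the spins in $B_n$. Since $M_{B(W)}\ge7C_1n$, Lemma \ref{spread} proves the case $j=0$.

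To pass from $B_m$ to $B_{2m}$, use the segments $\{t\}\times(m,2m]$ and then $(m,4m]\times\{t\}$, for $2m<t\le4m$. Lemma \ref{spread} applies because $\alpha m^2/4\ge7C_1m$.
\end{proof}

Let $\eta=\eps/16$, $r=\lfloor N^\eta\rfloor$ and $T=[0,2r]^2$. Given $\alpha$ and $n$, let $\mathcal S$ be the event that $Q_n$ is a germ and that $\sigma$ is regular at all scales $2^jn\le r$. It depends only on the spins in $T$. A translate of $T$ is a \textbf{success} if the corresponding translate of $\mathcal S$ occurs. The value of the threshold enters only through the next statement, which is proved in Section \ref{nucleation}.

\begin{lemma}[Nucleation Lemma]\label{nucl}
For large $N$ there are $\alpha\ge c_\eps/\log N$, an even $n$ with $28C_1/\alpha\le n\le C_\eps\log N$, and a probability measure $\mu$ with finite energy $\alpha$ such that:
\begin{enumerate}
\item[(a)] $\mu(\sigma)$ depends only on $H(\sigma)$, and $\mu(\Sigma_k)\ge N^{-C_\eps}$;
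\item[(b)] any given square of side at least $N^{1-\eta}/3$ contains a success with probability at least $1-\exp(-N^{c_\eps})$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:weak}]
Let $m=\lfloor N^{1-\eta}\rfloor$ and $I_i=((i-1)m,im]$ for $i=1,2,3$. Let $G$ be the following event:
\begin{itemize}
\item[(G1)] every segment of length at least $r/2$ is good, and every square of side $l\in[r,N/2]$ has margin at least $\alpha l^2/4$;
\item[(G2)] the lower left quarter of each square $I_i\times I_i$ contains a success.
\end{itemize}
By (\ref{fe}) and Lemma \ref{nucl}, the fraction of $\Sigma_k$ outside $G$ is at most $N^{C_\eps}\exp(-N^{c_\eps})$. It remains to show that $G\cap\Sigma_k$ lies in one class.

Let $D_i$ be the square formed by the sites with no coordinate in $I_i$. We claim that $D_i$ is free under the restriction of $\xi$ to its complement, provided that
\begin{equation}\label{cross}
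\begin{gathered}
\xi\text{ agrees on }I_i\times I_i\text{ with an element of }G,\text{ and all segments of length}\\
\text{at least }r\text{ contained in some }\{t\}\times I_i\text{ or }I_i\times\{t\}\text{ are good in }\xi.
\end{gathered}
\end{equation}
Take $i=1$, so that $D_1=(m,N]^2$. Apply Lemma \ref{double} to the success, up to the largest scale not exceeding $m/4$. Regularity at scales larger than $r$ follows from (G1). We obtain a free square $I\times J\subset Q_m$ of side at least $m/8$. The segments $\{t\}\times J$, $\max I<t\le N$, followed by the segments $[\min I,N]\times\{t\}$, $\max J<t\le N$, form a chain based on it. This chain avoids the set under which $I\times J$ is free, covers $D_1$, and is good whatever the spins in $D_1$. Since $\alpha m^2/256\ge4C_1N$, the claim follows from Lemma \ref{spread}.

Now let $\sigma,\sigma'\in G\cap\Sigma_k$. Let $\sigma_i$ equal $\sigma'$ on $D_1\cup\dots\cup D_i$ and $\sigma$ elsewhere. Then $\sigma_0=\sigma$, and $\sigma_3=\sigma'$ because a site has only two coordinates. The energies of $\sigma_1$ and $\sigma_2$ are $k+O(mN)$. Fix a square of side $\lfloor N/2\rfloor$ in $D_1\cap D_2\cap D_3$. Its margin in $\sigma'$ is much larger than $mN$, so by Lemma \ref{static}(a) we may change $\sigma_1$ and $\sigma_2$ in it to give them energy $k$.

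On $I_i\times I_i$, and on each of the sets $\{t\}\times I_i$ and $I_i\times\{t\}$, the configuration $\sigma_{i-1}$ agrees entirely with $\sigma$ or entirely with $\sigma'$. Thus it satisfies (\ref{cross}). Since $\sigma_{i-1}=\sigma_i$ off $D_i$, we get $\sigma_0\lra\sigma_1\lra\sigma_2\lra\sigma_3$.
\end{proof}

\section{Nucleation Lemma}\label{nucleation}

We distinguish two cases, separated by a constant $\rho_0=\rho_0(\eps)\le\eps$ which is chosen in Subsection \ref{low}.

\subsection{Densities bounded away from zero}\label{high}

Suppose that $\rho_0\le\rho\le1-\rho_0$. By Lemma \ref{static}(a), $\Sigma_k$ is not empty. We claim that
\begin{equation}\label{crude}
|\Sigma_j|\le N^2e^{C_\eps|j-k|}\,|\Sigma_k|\quad\text{for all even }j.
\end{equation}
For $j\ne k$ let $l=\lceil C'_\eps\sqrt{|j-k|}\,\rceil$, with $C'_\eps$ large. If $l>N/2$, then $|\Sigma_j|\le2^{4l^2}$ and we are done. Otherwise let $\sigma\in\Sigma_j$. The average of $H_B(\sigma)$ over the squares $B$ of side $l$ is $j(l^2+l)/N^2$, and a unit shift of $B$ changes $H_B$ by $O(l)$. Hence some $B$ has $H_B=jl^2/N^2+O(l)$. The number $h=H_B+k-j$ equals $2\rho l^2+O(|j-k|+l)$, so it lies in the range of Lemma \ref{static}(a). Changing $\sigma$ in $B$ defines a map from $\Sigma_j$ to $\Sigma_k$ which is at most $N^22^{l^2}$ to one. This proves (\ref{crude}).

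Let $\mu(\sigma)$ be proportional to $e^{-C_\eps|H(\sigma)-k|}$, with the constant of (\ref{crude}). Then (a) holds and $\mu$ has finite energy $\alpha=\alpha(\eps)$. Let $n$ be a large even constant depending on $\alpha$. If $Q_n$ is striped, it is a nucleus with $W=Q_n$. The conditions which define regularity concern disjoint sets outside $Q_n$. By (\ref{fe}), they all hold with conditional probability at least
\begin{equation}\label{cont}
\prod_{j\ge0}\big(1-e^{-c\alpha2^jn}\big)^{2^{j+1}n+1}\ge\exp\big(-Cne^{-c\alpha n}\big).
\end{equation}
So $\mathcal S$ has probability at least $c_\eps$, given any spins outside $T$. The square in (b) contains at least $cN^{2-4\eta}$ disjoint translates of $T$, and (b) follows.

\begin{remark}\label{rem:local}
The last paragraph uses only that $\alpha$ is a constant. For $i=1$, the proof of the claim (\ref{cross}) involves only sites of $Q_N$. Hence, for any measure on $\{-1,+1\}^{\mathbb Z^2}$ with finite energy, the square $(\lfloor N^{1-\eta}\rfloor,N]^2$ is free under the remaining spins of $Q_N$ with probability tending to one. This holds uniformly in the spins outside $Q_N$ and for all translates.
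\end{remark}

\subsection{Growth of a droplet}

At low density a striped square of the required size is too rare. We show that a much smaller one is enough if the minus spins around it allow a bootstrap droplet to grow. Let
\[
h_t=[1,t-2]\times\{t\},\qquad v_t=\{t\}\times[1,t-2].
\]
These sets are pairwise disjoint.

\begin{lemma}\label{growth}
There are constants $C_5,C_6$ with the following property. Let $\ell\ge1$ and $C_5\ell\le n_0\le n/2$. Suppose that:
\begin{enumerate}
\item[(i)] $\sigma=\zeta$ on $Q_{n_0}$;
\item[(ii)] for $n_0<t\le n$, both $h_t\cup h_{t+1}$ and $v_t\cup v_{t+1}$ contain a minus spin;
\item[(iii)] each row and each column of $Q_{n+1}$ has at most $\ell$ minus spins outside $Q_{n_0}$;
\item[(iv)] there are at least $C_6n$ walls with both ends in $(n/2,n]^2$.
\end{enumerate}
Then $Q_n$ is a germ.
\end{lemma}

\begin{proof}
We go from $Q_{n_0}$ to $Q_n$ through rectangles $R$, adding alternately a row at the top and a column on the right. The two kinds of step are symmetric, so we describe the step from $R=[1,a]\times[1,b]$ to $R'=[1,a]\times[1,b+1]$. By (ii) there is $i\in[1,a]$ such that $\sigma$ has a minus spin at $(i,b+1)$ or at $(i,b+2)$.

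\smallskip
\textbf{The released energy.} Let $\bar\omega_R$ be $\sigma$ with all the spins of $R$ set to $-1$, and let
\[
s_R=n_0^2+H(\bar\omega_{Q_{n_0}})-H(\bar\omega_R),\qquad w_R=\lfloor\sqrt{s_R}\rfloor .
\]
With $E=H(\sigma)$, condition (i) gives
\begin{equation}\label{surplus}
E-H(\bar\omega_R)=s_R+O(n_0).
\end{equation}
Starting from column $i$, one passes from $\bar\omega_R$ to $\bar\omega_{R'}$ by reversing plus spins which have at least two minus neighbours. Hence $s_{R'}\ge s_R$.

Next, setting the first $t\le a$ spins of row $b+1$ to $-1$ changes $H(\bar\omega_R)$ by $O(\ell)$. Indeed, the change would be $O(1)$ if rows $b+1$ and $b+2$ of $Q_{n+1}$ had no minus spins, and by (iii) they have at most $2\ell$. In particular $s_{R'}-s_R\le C\ell\le n_0$ if $C_5$ is large. It follows that $n_0\le w_R\le w_{R'}\le w_R+1$. After $j$ steps $\sqrt{s_R}\le n_0+j/2$, so $w_R$ never exceeds the shorter side of $R$. Let $W_R$ be the square of side $w_R$ in the upper right corner of $R$.

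\smallskip
\textbf{The background.} Let $\omega_R$ be obtained from $\bar\omega_R$ by setting to $+1$ each site of $R$ whose upper or right neighbour lies outside $R$ and has spin $-1$. At most $2\ell$ sites are changed. Every bond which leaves $R$ upwards or to the right now has a plus spin at one of its ends.

If a segment is not open, then the spins on it and on its two end neighbours have period two. So it is open whenever these spins include a plus and two consecutive minuses. Therefore all columns of $R$ of length at least $n_0$ which reach the top of $R$ are open in $\omega_R$, and they remain so when extended by one site. The same holds for rows which reach the right side of $R$. This criterion does not involve the adjacent lines.

\smallskip
\textbf{One step.} By (i), $\sigma$ is of the form $[\omega_R,W_R]$ for $R=Q_{n_0}$. We pass from $[\omega_R,W_R]$ to $[\omega_{R'},W_{R'}]$ by the operations (M1) and (M2).
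\begin{enumerate}
\item Slide the cluster along the top of $R$ until it meets column $i$.
\item Add the row above it. This row is open. Otherwise, for each of its sites, the left, right and upper neighbours would agree. The minus spin in column $i$ would then force at least $w_R/2-1>\ell$ minus spins in row $b+1$.
\item Slide the cluster, whose top is now in row $b+1$, to the left side of $R$. Then slide it to the right side, replacing $\omega_R$ by $\omega_{R'}$ column by column. The two backgrounds differ only in the two top rows of $R'$, and the columns crossed are open in both.
\item Remove the bottom row of the cluster. If $w_{R'}>w_R$, add a row at the bottom and a column on the left. These lines reach the right side or the top of $R'$, so they are open.
\end{enumerate}
Each background $\omega$ used here has $H(\omega)=H(\bar\omega_R)+O(\ell)$. Each position $W$ of the cluster has $H_W(\omega)=O(w_R)$ and $|W|=s_R+O(w_R)$. By (\ref{surplus}), the left side of (\ref{budget}) is $O(w_R)$. So (\ref{budget}) holds when $C_5$ is large.

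\smallskip
\textbf{The nucleus.} We have reached $[\omega_R,W_R]$ with $R=Q_n$. By (iv), $E-H(\bar\omega_R)\ge(C_6-4)n$, and so $w_R^2\ge(C_6-C)n$. Slide the cluster along the top side and back, leaving stripes in the last four rows. Then do the same along the right side. The new lines are good. The backgrounds differ from $\bar\omega_R$ at $O(n)$ sites, so the left side of (\ref{budget}) is $O(n)$. If $C_6$ is large, (\ref{budget}) holds and $|W_R|\ge C_4n$. All flips have taken place in $Q_n$, which is now a nucleus.
\end{proof}

\subsection{Contours}

The edges dual to the walls form a graph with even degrees. Its connected components are the \textbf{contours}. A contour of length four is a \textbf{unit contour}, and all others have length at least six. There are at most $N^24^l$ contours of length $l$.

\begin{lemma}\label{contours}
Let $z\le1/8$ and $r'<N$. Let $\mu(\sigma)$ be proportional to $F(H(\sigma))$, where $F(j)\le z^lF(j-l)$ for all even $l$ with $4\le l\le j$. The probability that some contour has length at least $r'$ is at most $\exp(2N^2(4z)^{r'})-1$. Given that there is none, the set of contours is stochastically dominated by the random set which contains each contour $\gamma$ shorter than $r'$ independently with probability $z^{|\gamma|}$.
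\end{lemma}

\begin{proof}
Every family of vertex disjoint contours shorter than $N$ corresponds to exactly two configurations. Erasing all the long contours shows that they form a given family, of total length $l$, with probability at most $z^l$. Summing over nonempty families gives the first claim. Suppose now that there is no long contour. Erasing $\gamma$ shows that it is present with conditional probability at most $z^{|\gamma|}$, given the status of all other contours. Revealing the contours one at a time gives the domination.
\end{proof}

\begin{lemma}\label{ratio}
Let $j$ be even and $N$ large.
\begin{enumerate}
\item[(a)] If $j\le N^2/24$, then $\displaystyle\max\big(|\Sigma_{j-4}|,|\Sigma_{j-6}|\big)\le\frac{j}{4(N^2-12j)}\,|\Sigma_j|$.
\item[(b)] For each $\delta>0$ there is $\rho_1>0$ such that $\displaystyle|\Sigma_{j-4}|\ge(1-\delta)\frac{j}{4N^2}\,|\Sigma_j|$ if $N\le j\le\rho_1N^2$.
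\end{enumerate}
\end{lemma}

\begin{proof}
(a) To a configuration of energy at most $j$ one can add a unit contour, or the contour of a horizontal domino, in at least $N^2-12j$ ways without touching the existing contours. An element of $\Sigma_j$ has at most $j/4$ contours. The claim follows by double counting.

(b) By double counting again, it is enough to show that the average number of unit contours in $\Sigma_j$ is at least $(1-\delta)j/4$. Let $y^4=j/(4N^2)$. Iterating (a) and using Stirling's formula,
\[
|\Sigma_j|\ge N^{-C}y^{-j}\exp(j/4-Cy^4j).
\]
Give weight $y^4$ to unit contours and weight $(2y)^{|\gamma|}$ to the others. For small $y$, the total weight of all families of contours is at most $\exp(j/4+Cy^2j)$. An element of $\Sigma_j$ with fewer than $(1-\delta/2)j/4$ unit contours has weight at least $y^j2^{\delta j/2}$. Such elements thus form a fraction at most $N^Ce^{Cy^2j}2^{-\delta j/2}$ of $\Sigma_j$. This is below $\delta/2$ if $\rho_1$ is small and $N$ is large.
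\end{proof}

\subsection{Low densities}\label{low}

Suppose that $\rho\le\rho_0$, and set $p=\rho/2=k/(4N^2)$. By (\ref{above}),
\begin{equation}\label{pbig}
p\ge(\lambda+\eps/2)/\log N .
\end{equation}
We choose first a large $K$, then a small $\delta$, and then a small $\rho_0$, all depending only on $\eps$. Let $n$ be an even integer in $[K/p,K/p+2]$.

\subsubsection{\textbf{The reference measure}}

Let $z_\pm^4=(1\pm\delta)p$. Let $\mu$ be proportional to $F(H)$, where
\[
F(j)=z_+^{\,j-k}\quad(j\le k),\qquad F(j)=z_-^{\,j-k}\quad(j\ge k).
\]
Then $z_-^l\le F(j+l)/F(j)\le z_+^l$ for $l\ge0$. So $\mu$ has finite energy $\alpha=p/2$, and Lemma \ref{contours} applies with $z=z_+$.

By Lemma \ref{ratio}, along steps of length four the quantity $F(j)|\Sigma_j|$ is nondecreasing for $j\le k$ and nonincreasing for $k\le j\le\rho_1N^2$. The same lemma gives $|\Sigma_{k\pm2}|\le N^C|\Sigma_{k-6}|\le N^C|\Sigma_k|$. For $j>\rho_1N^2$ we have $F(j)|\Sigma_j|\le z_-^{\rho_1N^2/2}2^{N^2}\le1$ if $\rho_0$ is small. Hence $\mu(\Sigma_k)\ge N^{-C}$, which is part (a) of Lemma \ref{nucl}.

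\subsubsection{\textbf{Independent spins}}

Let $n_0=\lfloor p^{-1/3}\rfloor$ and $\ell=\lfloor p^{-1/4}\rfloor$. Let $\mathcal A$ be the event that conditions (ii), (iii) and (iv) of Lemma \ref{growth} hold, with $\ell-2$ in place of $\ell$. Let $\mathbb P$ be the product measure on $Q_{n+1}$ under which a spin is $+1$ with probability $e^{-q}$, where $q=\log(1+z_-^4)\ge(1-2\delta)p$.

As in \cite{H}, divide the indices $t$ into the overlapping blocks $[jn_0+1,(j+1)n_0+1]$, $j\ge1$. By Harris' inequality, (H1) and (H2), condition (ii) has probability at least
\[
\exp\Big(-2(n_0+1)\sum_{j\ge1}g\big(j(n_0-1)q\big)\Big)\ge\exp\Big(-\frac{n_0+1}{n_0-1}\,\frac{2\lambda}{q}\Big).
\]
Now condition on which of the sets $h_t,v_t$ contain a minus spin. These sets remain independent. The number of minus spins in one of them is dominated by one plus its unconditioned law, and a given site of it is minus with probability at most $q+1/(t-2)$. A row contains at most one $h_t$ and meets each $v_t$ at most once. Its number of minus spins is therefore dominated by one plus a sum of independent Bernoulli variables of total mean $O(K+\log n)$. The same holds for columns. So (iii) has conditional probability at least $1/2$ when $p$ is small.

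Finally, for large $K$, (\ref{fe}) shows that (iv) fails with probability at most $e^{-cK^2/p}$, which is negligible in comparison. Altogether,
\begin{equation}\label{bern}
\mathbb P(\mathcal A)\ge e^{-(2\lambda+C\delta)/p}.
\end{equation}

\subsubsection{\textbf{One trial}}

Let $\mathcal R$ be the event that all the spins of the ring $[0,n+2]^2\setminus Q_{n+1}$ are equal. Let $\mu_T$ be $\mu$ conditioned on arbitrary spins outside $T$. We claim that
\begin{equation}\label{trial}
\mu_T(\mathcal S)\ge\theta\,\mu_T(\mathcal R),\qquad \theta=e^{-(2\lambda+\eps/4)/p}.
\end{equation}
Condition on the spins outside $Q_{n+1}$ and suppose that the ring is plus. Relative to the all plus configuration of $Q_{n+1}$, a configuration with $s$ minus spins has weight at least $z_-^{4s}$. Summing over families of contours, the total weight is at most $\exp((n+1)^2(z_+^4+Cz_+^6))$. The conditional probability of $\mathcal A$ is thus at least
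\[
\mathbb P(\mathcal A)\exp\big((n+1)^2(q-z_+^4-Cz_+^6)\big)\ge\mathbb P(\mathcal A)\,e^{-C\delta K^2/p}.
\]
If the ring is minus, the same holds for $-\sigma$, and in what follows we reverse all signs.

We now drop the requirement on the ring. Overwrite with $\zeta$ the square $Q_{n_0}$ and the segments $\{n+1\}\times[n-5,n-2]$ and $[n-5,n-2]\times\{n+1\}$. By finite energy this costs at most a factor $\alpha^{n_0^2+8}\ge e^{-\delta/p}$ in probability. All the hypotheses of Lemma \ref{growth} then hold, so $Q_n$ is a germ. The two segments with $t=n+1$ in the definition of regularity are good.

The other regularity conditions concern disjoint sets outside $Q_{n+1}$, once we disregard the corner $(n+1,n+1)$ in counting the bonds of $B_n$. By (\ref{cont}) they hold with conditional probability at least $\exp(-CKe^{-cK}/p)$. Together with (\ref{bern}), this proves (\ref{trial}) for $K$ large and $\delta$ small.

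\subsubsection{\textbf{Many trials}}

In the square of Lemma \ref{nucl}(b) place translates $T_1,\dots,T_J$ of $T$ at mutual distance at least $r$, with $J\ge cN^{2-4\eta}$. Let $\mathcal R_i,\mathcal S_i$ be the corresponding events. The event $\mathcal R_i$ holds if no contour crosses a bond of the ring. For the independent contours of Lemma \ref{contours}, with $r'=r$, this happens independently for different $i$, with probability at least $e^{-CK}$. Hence at least $e^{-CK}J/2$ of the $\mathcal R_i$ occur, except with $\mu$-probability $\exp(-N^{c_\eps})$.

The variable $Y_i=\mathbf 1_{\mathcal S_i^c}(1+\theta\mathbf 1_{\mathcal R_i})$ depends only on the spins in $T_i$. By (\ref{trial}), its conditional expectation given the other spins is at most one. Therefore $E_\mu[\prod_iY_i]\le1$, and
\[
\mu\big(\text{no }\mathcal S_i\text{ occurs and at least }e^{-CK}J/2\text{ of the }\mathcal R_i\text{ occur}\big)\le(1+\theta)^{-e^{-CK}J/2}.
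\]
By (\ref{pbig}), $\theta\ge N^{-2+\eps/2}$, so $\theta J\ge cN^{\eps/4}$. This proves part (b) and completes the proof of Lemma \ref{nucl}. \qed

\section{The Frozen Regime}\label{frozen}

Here we prove Theorem \ref{th:strong}. The main theorem of \cite{H} cannot be applied directly, because groups of adjacent minority spins are much more frequent in $\Sigma_k$ than under a product measure. We need a version of Holroyd's upper bound which tolerates some additional sites in arbitrary positions. Its proof is a short form of his argument.

\subsection{Bootstrap percolation with additional sites}

\begin{lemma}\label{robust}
For every $\eps'>0$ there is $K$ such that the following holds for small $p$. Let $R$ be a rectangle with semiperimeter in $[K/p,3K/p]$, and let $D$ be a deterministic set with $|D|\le160/(p\log(1/p))$. If $A$ contains each site independently with probability $p$, then $A\cup D$ spans $R$ with probability at most $e^{-(2\lambda-\eps')/p}$.
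\end{lemma}

\begin{proof}
Let $q=-\log(1-p)$. We multiply all side lengths by $q$, and write $\phi$ for the rescaled semiperimeter. By (H1), we can choose $s_0,\nu>0$ small and $K$ large so that $\hat g(s)=g(s+s_0)$ satisfies
\[
2(1-\nu)\int_0^{K/2}\hat g>2\lambda-\eps'.
\]
Then choose $\delta<s_0$ with $g(\delta)\ge2g(s_0)$ and $\delta e^{4g(s_0)}\le\nu\hat g(4K)$.

\smallskip
\textbf{The cost function.} Let $U(a,b)$ be the infimum of $\int(\hat g(y)\,dx+\hat g(x)\,dy)$ over increasing piecewise linear paths from the origin to a point of $[a,\infty)\times[b,\infty)$. We write $U(R)$ for its value at the rescaled sides of $R$. The function $U$ is increasing and $U(a,b)\le g(s_0)(a+b)$. Since $\hat g$ decreases, concatenation of paths shows that $U$ is subadditive and that
\begin{equation}\label{Ustep}
U(a+s,b+t)\le U(a,b)+s\hat g(b)+t\hat g(a).
\end{equation}
Let $V$ be the symmetric function given for $a\le b$ by $V(a,b)=2\int_0^a\hat g+(b-a)\hat g(a)$. Convexity of $\hat g$ gives $\partial_aV\le\hat g(b)$ and $\partial_bV\le\hat g(a)$. So the cost of a path is at least the value of $V$ at its end, and hence
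\begin{equation}\label{Ulow}
U(a,b)\ge2\int_0^{(a+b)/2}\hat g .
\end{equation}

\smallskip
\textbf{Crossings.} Call a set empty if it misses $A\cup D$. A spanned rectangle has no two consecutive empty rows or columns. Consider $m$ adjacent columns of rescaled height at most $s$, of which $j$ are declared nonempty. Applying (H2) to the at most $j+1$ runs of other columns, we see that no two consecutive columns are empty with probability at most
\begin{equation}\label{gap}
\exp\big(-g(s)(m-2j-1)\big).
\end{equation}

Let $S\subset R$ have rescaled sides $(a,b)$ and $(a+s,b+t)$, with $s+t\le\delta$ and $\phi(R)\le4K$. Let $\Delta(S,R)$ be the event that $R$ has no two consecutive empty columns on the left or on the right of $S$, and no two consecutive empty rows below or above $S$. It depends only on $R\setminus S$. Condition on the part of $A$ in the four corners of $R\setminus S$, and let $Y$ be its cardinality. The four remaining strips are independent, so by (\ref{gap}) the conditional probability of $\Delta(S,R)$ is at most
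\[
\exp\Big(-\frac{s\hat g(b)+t\hat g(a)}{q}+4g(s_0)(|D|+Y+1)\Big).
\]
Moreover $\mathbb E[e^{4g(s_0)Y}]\le\exp(e^{4g(s_0)}st/q)$. By the choice of $\delta$ and by (\ref{Ustep}),
\begin{equation}\label{Delta}
\mathbb P(\Delta(S,R))\le\exp\Big(-(1-\nu)\frac{U(R)-U(S)}{q}+o(1/p)\Big).
\end{equation}

\smallskip
\textbf{Induction.} We show by induction on $j$ that, uniformly over the rectangles with $\phi(R)\le\min(j\delta/2,4K)$,
\begin{equation}\label{ind}
\mathbb P(R\text{ is spanned})\le\exp\big(-(1-\nu)U(R)/q+o(1/p)\big).
\end{equation}
If $\phi(R)\le\delta$, this follows from (\ref{gap}) in the longer direction, because $g(\delta)\max(a,b)\ge g(s_0)(a+b)\ge U(a,b)$.

Now let $R$ be spanned and $\phi(R)>\delta$. Let $S\subset R$ be minimal among the spanned rectangles with $\phi(S)\ge\phi(R)-\delta/2$. By (H3), $S$ is the closure of the union of two disjointly spanned rectangles $S',S''$. By minimality the induction hypothesis applies to both. Each side of $S$ exceeds the sum of the corresponding sides of $S'$ and $S''$ by at most one site, so
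\[
U(S)\le U(S')+U(S'')+2qg(s_0).
\]
The event $\Delta(S,R)$ occurs as well, and it is independent of the sites of $S$. The number of triples $(S,S',S'')$ is polynomial in $1/p$. The van den Berg--Kesten inequality \cite{G} and (\ref{Delta}) now give (\ref{ind}).

The number of induction steps does not depend on $p$. The lemma follows from (\ref{ind}) and (\ref{Ulow}).
\end{proof}

\subsection{Proof of Theorem \ref{th:strong}}

Let $p=z^4=(\lambda-\eps/4)/\log N$. Let $\mu(\sigma)$ be proportional to $z^{H(\sigma)}$ if $H(\sigma)=k$ or $H(\sigma)\le k-4$, and zero otherwise. Lemma \ref{contours} applies to $\mu$. By hypothesis $k/(4N^2)\le(\lambda-\eps/2)/\log N$, so for $j\le k$ the factor in Lemma \ref{ratio}(a) is at most $(1-c_\eps)p$. Summing over $j=k,k-4,\dots$ and over $j=k-6,k-10,\dots$, we get
\begin{equation}\label{mass}
\mu(\Sigma_k)\ge c_\eps\sqrt p .
\end{equation}

Take $K$ from Lemma \ref{robust} with $\eps'=\eps/4$. The \emph{box} of a contour shorter than $N$ is the set of sites inside the smallest rectangle which encloses it. Call $\sigma$ \textbf{confined} if all its contours are shorter than $K/p$ and no rectangle with semiperimeter in $[K/p,3K/p]$ is the closure of a union of boxes of its contours.

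We first show that almost all of $\Sigma_k$ is confined. By Lemma \ref{contours}, long contours have probability smaller than any power of $N$, and the other contours may be replaced by independent ones. Fix a rectangle $R$ as above. The unit contours give a set $A$ of independent sites of density $p$. Let $\Lambda$ be the total length of the other contours whose box lies in $R$. Then
\[
\mathbb E[z^{-\Lambda/4}]\le\exp(C|R|z^{9/2})=e^{o(1/p)}.
\]
So $\Lambda\le160/(p\log(1/p))$, except with probability $e^{-9/p}$. Let $D$ consist of the bottom rows and left columns of their boxes. Then $D$ spans each of these boxes, $|D|\le\Lambda$, and $D$ is independent of $A$. By Lemma \ref{robust}, a union bound over $R$ and (\ref{mass}), the fraction of $\Sigma_k$ which is not confined is at most
\[
C_\eps N^2p^{-3}\exp\big(-(2\lambda-\eps/4)/p\big)\le N^{-c_\eps}.
\]

It remains to bound the size of a class $\mathcal C$ which contains a confined configuration $\sigma$. Start from the boxes of its contours, and repeatedly replace two rectangles at graph distance at most two by the closure of their union, which is a rectangle. Since $\sigma$ is confined, no semiperimeter reaches $K/p$. We end with small rectangles at mutual distance at least three. Their complement is connected and contains no wall, so it has constant spin, say $+1$.

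Consequently, the closure $\mathcal M$ of the set of minus spins is a nonempty union of small rectangles at mutual distance at least three. At least four walls touch each of them, so there are at most $k/4$ of them. A site which flips legally has two minus neighbours, so $\mathcal M$ is the same for all elements of $\mathcal C$.

The translations which preserve $\mathcal C$ thus permute the rectangles of $\mathcal M$, and only the identity fixes one of them. There are therefore at most $k/4$ such translations. Hence $\mathcal C$ has at least $4N^2/k=2/\rho$ disjoint translates in $\Sigma_k$, and $|\mathcal C|\le(\rho/2)|\Sigma_k|$. \qed

\section{Ergodicity and Conductivity}\label{infinite}

We now prove Theorem \ref{th:inf}. Every Gibbs measure has finite energy $\alpha=\alpha(\beta)>0$. So Remark \ref{rem:local} applies, and flipping a given finite set of spins changes $\mu$ by a bounded density.

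\subsection{Proof of Theorem \ref{th:inf}(a)}

By the spectral theorem it is enough to show that an invariant $f\in L^2(\mu)$ is constant. Its Dirichlet form vanishes, so $c_x\nabla_xf=0$ almost surely for every $x$; see \cite[Chapter IV]{L}. Truncation preserves this property, so we may assume that $f$ is bounded. By Remark \ref{rem:local}, every finite set almost surely lies in a free square. Hence $f$ is almost surely unchanged by every finite modification which preserves the energy.

Fix $x$. For a distant site $y$, let $\mathcal E_y$ be the event that flipping both $x$ and $y$ preserves the energy. Given the spins at distance more than one from $y$, it has probability at least $\alpha^5$. On $\mathcal E_y$ we have $|\nabla_xf(\sigma)|=|\nabla_yf(\sigma^x)|$. Approximating $f$ in $L^1(\mu)$ by local functions, we get
\[
\alpha^5E_\mu|\nabla_xf|\le\liminf_{|y|\to\infty}E_\mu\big[|\nabla_xf|\mathbf 1_{\mathcal E_y}\big]\le\lim_{|y|\to\infty}E_\mu|\nabla_yf(\sigma^x)|=0 .
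\]
So $f$ is almost surely equal to a tail measurable function. Since $\mu$ is extremal, $f$ is constant. \qed

\subsection{Proof of Theorem \ref{th:inf}(b)}

We use a percolation argument, in the spirit of the proof of positive self-diffusion for the Kob--Andersen model in \cite{BlT}. Tile $\mathbb Z^2$ by squares of side $L$. The \emph{marked site} of a tile is its first site, if there is one, which is plus and has four plus neighbours in the tile. Two adjacent tiles are \emph{linked} if they have marked sites $u,v$ and if $\sigma^u\lra\sigma^v$ by flips within $\ell^\infty$ distance $4L$ of the two tiles.

The configurations $\sigma^u$ and $\sigma^v$ have the same energy and equal $\sigma$ off the two tiles. By Remark \ref{rem:local} with $N=3L$, the probability of a link tends to one as $L\to\infty$, uniformly in the spins at distance more than $5L$. By \cite{LSS} we can fix $L$ so that the links dominate supercritical independent bond percolation. For large $n$, an $n\times n$ block of tiles then has at least $c_\beta n$ edge disjoint left to right crossings by links, with probability at least $1/2$; see \cite[Chapter 11]{G}.

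Let $f$ be local and let $\Phi=X+\sum_x\tau_xf$. Flipping a marked site $u$ creates four walls, so $\nabla_u\Phi$ differs from $4u_1$ by at most a constant depending on $f$. If $n$ is large, the sum of $|\Phi(\sigma^v)-\Phi(\sigma^u)|$ along each crossing is therefore at least $n$. Summing over the at most $2n^2$ pairs of adjacent tiles of the block,
\[
\sum E_\mu\big[\mathbf 1_{\{\text{linked}\}}\,|\Phi(\sigma^v)-\Phi(\sigma^u)|\big]\ge c_\beta n^2/2 .
\]
For a linked pair, write $\Phi(\sigma^v)-\Phi(\sigma^u)$ as a telescopic sum along a legal path without repetitions. Each configuration on the path is obtained from $\sigma$ by flipping a subset of a fixed set of $O(L^2)$ sites. By finite energy and translation invariance, each term above is at most $C_{\beta}E_\mu[c_0|\nabla_0\Phi|]$. Thus $E_\mu[c_0|\nabla_0\Phi|]$ is bounded below by a positive constant which does not depend on $f$. The Cauchy--Schwarz inequality gives $\kappa(\mu)>0$. \qed

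\end{document}
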